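\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}

\title{On triple collisions of Brownian particles\\ and strong solutions beyond them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ Brownian particles on the line, with bounded measurable drift and a covariance matrix that is H\"older continuous on each cell of a polyhedral partition. We give a necessary and sufficient condition for any prescribed collision of three or more particles, including the critical case. Under a matching condition between the cells, the absence of all multiple collisions reduces to explicit inequalities. For rank-based systems, we show that concavity of the variances at one rank does not exclude a triple collision at that rank. We also show that the conjectured failure of strong solutions after a triple collision occurs for sufficiently convex variances, but that the conjecture is false in general.
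\end{abstract}

\section{Introduction}

Three independent Brownian motions on the line never meet, because their differences form a planar Brownian motion. This is a borderline fact, and arbitrarily small jumps in the diffusion coefficients can destroy it. Consider a weak solution of
\begin{equation}\label{sde}
dX(t)=\mu(X(t))\,dt+\sigma(X(t))\,dW(t),\qquad X(0)=x_0\in\R^n,
\end{equation}
where $\mu$ and $\sigma$ are bounded and measurable, and $A=\sigma\sigma'$ is uniformly positive-definite and continuous on each cell of a polyhedral partition. Ichiba and Karatzas \cite{IK} asked when
\begin{equation}\label{none}
\PP\bigl(X_i(t)=X_j(t)=X_k(t)\text{ for some }t>0\bigr)=0.
\end{equation}
By comparison with Bessel processes they found one sufficient condition for \eqref{none} and one for its failure, and they noted the gap between the two. For variances assigned by rank, they proved \eqref{none} when the variances are linear in the rank. After progress by Ichiba, Karatzas and Shkolnikov \cite{IKS}, Sarantsev \cite{S} showed that a rank-based system avoids all triple collisions exactly when its variances are concave. For collisions of higher order, sufficient conditions for absence are in \cite{BS,IS}. DeBlassie \cite{DB} found a sharp test for a scale-invariant diffusion to hit the origin, apart from a critical case.

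In Section 2 we close the gap for all piecewise H\"older coefficients and all $n$. Proposition \ref{main} shows that \eqref{none} holds if and only if an averaged effective dimension is at least two at every point of the collision set. The main difficulty is the critical value two, at which Brownian motion itself lies. For merely continuous coefficients the test is valid away from this value, and it can fail at this value.

In Section 3 we make the test explicit. Proposition \ref{ridge} evaluates it in codimension two. Proposition \ref{bal} shows that, under a matching condition, codimension two is all that has to be checked. In particular, Sarantsev's criterion extends to state-dependent variances, and it is unaffected by adding independent noise with any H\"older covariance.

Section 4 treats two open questions about rank-based systems. Proposition \ref{local} answers in the negative a question of Bruggeman and Sarantsev \cite{BS} about collisions at a given rank. Proposition \ref{strong} concerns the conjecture in \cite[Remark 1]{IKS} that strong solutions do not exist beyond the first triple collision. We prove the conjecture for an explicit range of variances and disprove it for another range. The proofs of the propositions are in the Appendix.

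\section{A general criterion}

\subsection{The setting}

Let $\cH$ be a finite family of hyperplanes in $\R^n$ that includes all the hyperplanes $\{x_i=x_j\}$. It divides $\R^n$ into relatively open convex polyhedra, called \emph{faces}. Every finite polyhedral partition has a refinement of this kind. Faces of codimension $0$, $1$ and $2$ are called \emph{chambers}, \emph{walls} and \emph{ridges}. We call $A$ piecewise continuous, H\"older or constant if its restriction to each chamber $\cR$ extends to a continuous, locally H\"older or constant function $A_\cR$ on the closure of $\cR$. We do not assume uniqueness in law for \eqref{sde}.

A set is \emph{polar} if every weak solution, from every $x_0$, almost surely avoids it at all positive times. It is \emph{attained} if every weak solution visits it during $(0,T]$ with positive probability, for every $T>0$.

\subsection{Removal of drift}

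Since $\sigma^{-1}\mu$ is bounded, Girsanov's theorem removes the drift on each finite time interval without changing the null sets. In deciding whether a set is polar or attained, we may therefore take $\mu\equiv0$.

\subsection{Averaging the effective dimension}

Let $z$ belong to a face $F$ of codimension $d\ge2$, and let $\Pi$ be the orthogonal projection onto the normal space of $F$, which we identify with $\R^d$. For almost every $u\in\R^d$, the points $z+\eps u$ lie in a single chamber $\cR$ for all small $\eps>0$. Set
\[
A^z(u):=\Pi A_\cR(z)\Pi .
\]
This matrix is constant on each of finitely many polyhedral cones. By Bass and Pardoux \cite{BP}, the driftless diffusion $U$ with covariance $A^z$ is unique in law. Let $\Theta$ be the direction $U/|U|$, run in the clock $s=\int_0^t|U|^{-2}dt$. By scaling, $\Theta$ is a Markov process on the unit sphere.

\begin{lm}\label{cone}
The process $\Theta$ has a unique invariant probability measure $\nu$. Put
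\begin{equation}\label{delta}
\delta(z):=\frac{\int\tr A^z(\theta)\,\nu(d\theta)}{\int\theta'A^z(\theta)\theta\,\nu(d\theta)}.
\end{equation}
From any nonzero starting point, $U$ hits the origin with probability one if $\delta(z)<2$, and with probability zero if $\delta(z)\ge2$.
\end{lm}

Apart from the value $\delta=2$, this test is due to DeBlassie \cite{DB}, who also treated that value in some planar cases; see also \cite{DB2}. We claim no novelty for the lemma, and we prove it because we need its uniform estimates. Our main result transfers the test to \eqref{sde}.

\begin{prop}\label{main}
Let $A$ be piecewise continuous, and let $F$ be a face of codimension at least two.
\begin{enumerate}
\item[(i)] If $\delta(z)<2$ for some $z\in F$, then $F$ is attained.
\item[(ii)] If $\delta(z)>2$ for all $z\in F$, then $F$ is polar.
\item[(iii)] If $A$ is piecewise H\"older and $\delta(z)\ge2$ for all $z\in F$, then $F$ is polar.
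\end{enumerate}
In particular, for piecewise H\"older $A$ and distinct $i,j,k$, property \eqref{none} holds if and only if
\[
\delta(z)\ge2\qquad\text{whenever } z_i=z_j=z_k .
\]
\end{prop}

Every pattern of multiple or simultaneous collisions, whether specified by names or by ranks, is a finite union of such faces. The proposition therefore decides all these patterns.

\begin{rem}
On a ridge in $\{x_1=x_2=x_3\}$, the number $\delta(z)$ is a weighted average of the ratio $\tr A^z(\theta)/\theta'A^z(\theta)\theta$. This ratio is the limit at $z$ of the function $\widetilde R$ of \cite{IK}. Propositions 1 and 2 of that paper require $\widetilde R$ to stay on one side of $2$ everywhere. In return, they need no H\"older condition, and the second gives a collision with probability one in the driftless case.
\end{rem}

\begin{rem}
Part (iii) fails for merely continuous coefficients, as an example of the type of Gilbarg and Serrin \cite{GS} shows. Near the origin of the normal plane take the covariance $I+2uu'/(|u|^2\log(1/|u|))$. Then $\delta=2$. However, the scale function of the radial part has the integrable derivative $r^{-1}(2+\log(1/r))^{-2}$, and Feller's test shows that the origin is hit.
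\end{rem}

\section{Explicit criteria}

\subsection{Ridges}

Let $z$ lie on a ridge, and let the walls meet the normal plane along rays with angles $\theta_1<\dots<\theta_l$ in $[0,2\pi)$. With $e=(\cos\theta,\sin\theta)'$ and $e^\perp=(-\sin\theta,\cos\theta)'$, set
\[
w(\theta):=(e^\perp)'A^z(e)\,e^\perp,\qquad q(\theta):=e'A^z(e)\,e^\perp .
\]
Let $m$ be a positive step function on $\R$, with jumps only at the $\theta_j$ modulo $2\pi$, such that $mw$ is continuous. It is unique up to a constant factor. Define
\[
H:=\frac{m(\theta)}{m(\theta+2\pi)},\qquad
c_j:=(mq)(\theta_j+)-(mq)(\theta_j-),\qquad
K(\theta):=\int_\theta^{\theta+2\pi}\frac{d\varphi}{m(\varphi)w(\varphi)}.
\]
Here $H$ is a constant. The integrals are elementary: over a sector where $A^z=B$, the integral of $1/w$ is $(\det B)^{-1/2}$ times the aperture of the image of the sector under $B^{-1/2}$.

\begin{prop}\label{ridge}
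The number $2-\delta(z)$ has the same sign as
\[
J(z):=\sum_{j=1}^lc_jK(\theta_j)+\tfrac12(H-1)\log H .
\]
Thus, for piecewise H\"older $A$, a ridge is polar if and only if $J\le0$ on it.
\end{prop}

For three particles whose covariance matrix is an arbitrary function of their order, this settles \eqref{none} by one inequality in closed form.

\subsection{Balanced coefficients}

Call $A$ \emph{balanced} if, for each $z$, the chambers whose closures contain $z$ carry weights $m_\cR>0$ with the following property. Whenever two of them share a wall with unit normal $\mathbf n$, the quantity $m_\cR\,\mathbf n'A_\cR(z)\mathbf n$ is the same for both. On a ridge this means that $H=1$. Then $K$ is constant, and $J(z)$ has the sign of
\begin{equation}\label{c}
c(z):=\sum_jc_j=\sum_{\text{walls}}e'\bigl(m_+A_+(z)-m_-A_-(z)\bigr)\mathbf n .
\end{equation}
Here $e$ is the unit vector normal to the ridge that points into the wall, and $\mathbf n$ points from the side $-$ to the side $+$.

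\begin{prop}\label{bal}
Let $A$ be piecewise H\"older and balanced. All faces of codimension at least two are polar if and only if $c\le0$ on every ridge. In that case $\delta>2$ on all faces of codimension at least three.
\end{prop}

Write $x_{(1)}\ge\dots\ge x_{(n)}$ for the ranked coordinates of $x$, and $r_i(x)$ for the rank of $x_i$, with ties broken by the index.

\begin{cor}\label{conc}
Suppose that
\[
A(x)=\diag\bigl(a_{r_1(x)}(x),\dots,a_{r_n(x)}(x)\bigr)+\Gamma(x),
\]
where the functions $a_k$ and the matrix $\Gamma$ are locally H\"older on $\R^n$. There are no triple collisions if and only if, for $1<k<n$,
\[
a_{k-1}(z)+a_{k+1}(z)\le2a_k(z)\qquad\text{whenever }z_{(k-1)}=z_{(k)}=z_{(k+1)}.
\]
\end{cor}

\begin{proof}
Let $\cH$ consist of the hyperplanes $\{x_i=x_j\}$. The variance normal to each wall is continuous across it, so $A$ is balanced with $m\equiv1$. The matrix $\Gamma$ contributes nothing to \eqref{c}. On a ridge where two disjoint pairs are tied, every term of \eqref{c} vanishes. On a ridge where ranks $k-1,k,k+1$ are tied there are six walls. Taking $e=(2,-1,-1)'/\sqrt6$ and $\mathbf n=(0,1,-1)'/\sqrt2$, we see that three of them contribute $(a_{k+1}-a_k)/\sqrt3$ each. The other three contribute $(a_{k-1}-a_k)/\sqrt3$ each. Hence $c=\sqrt3\,(a_{k-1}-2a_k+a_{k+1})$, and Propositions \ref{ridge} and \ref{bal} apply.
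\end{proof}

\begin{rem}
The case of constant $a_k$ and $\Gamma=0$ is the theorem of Sarantsev \cite{S}. His proof uses the fact that the gaps between ranked particles form a reflected Brownian motion. In Corollary \ref{conc} the gaps need not be Markovian.
\end{rem}

\section{Application}

\subsection{Collisions at a given rank}

Consider the driftless rank-based system
\begin{equation}\label{rank}
dX_i(t)=\sigma_{r_i(X(t))}\,dW_i(t),\qquad 1\le i\le n,
\end{equation}
with constants $\sigma_k>0$, and put $a_k:=\sigma_k^2$. Bruggeman and Sarantsev \cite[Section 1.2]{BS} asked whether the single inequality $a_{k-1}+a_{k+1}\le2a_k$ excludes a collision of the ranks $k-1,k,k+1$. It does not.

\begin{prop}\label{local}
Let $n\ge4$ and fix $\sigma_2,\dots,\sigma_n$. If $\sigma_1$ is large enough, the line $\{x_1=\dots=x_n\}$ is attained, with or without a bounded drift. In particular, ranks $2,3,4$ can collide even when $a_2+a_4<2a_3$.
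\end{prop}

\subsection{Strong solutions}

Equation \eqref{rank} has a pathwise unique strong solution up to the first triple collision \cite{IKS}. To describe what happens afterwards, put $\Delta_k:=(a_{k-1}a_k+a_ka_{k+1}+a_{k-1}a_{k+1})^{1/2}$ and
\begin{equation}\label{alpha}
\alpha_k:=\Bigl(\arctan\frac{a_{k-1}-a_k}{2\Delta_k}+\arctan\frac{a_{k+1}-a_k}{2\Delta_k}\Bigr)\Big/\arctan\frac{\Delta_k}{a_k},\qquad 1<k<n.
\end{equation}
This is the exponent of Varadhan and Williams \cite{VW} for the two gaps adjacent to rank $k$. It is less than one, and it has the sign of $a_{k-1}-2a_k+a_{k+1}$.

\begin{prop}\label{strong}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] If $\alpha_k>2/3$ for some $k$, then for every $x_0$ equation \eqref{rank} has no strong solution on $[0,\infty)$, and pathwise uniqueness fails.
\item[(ii)] Let $a^0\in(0,\infty)^n$ be concave, with no three consecutive terms equal. For all $a$ in a neighborhood of $a^0$, and every $x_0$ with no three coordinates equal, equation \eqref{rank} has a pathwise unique strong solution on $[0,\infty)$.
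\end{enumerate}
\end{prop}

For example, $(a_1,a_2,a_3)=(25,1,1)$ has $\alpha_2=0.72\ldots$, so there is no strong solution. For $(a_1,a_2,a_3)=(1,2,3+\eps)$ with small $\eps>0$, a triple collision occurs almost surely, and yet the solution is strong for all time. This disproves the conjecture of \cite{IKS}.

\begin{rem}
Ichiba and Karatzas \cite{IK2} showed that strength is lost in a degenerate three-particle system whose middle variance is zero. Hajri and Raimond \cite{HR} obtained a related result on star graphs. The proof of (i) follows Tsirelson's idea \cite{T} of comparing two solutions driven by almost identical noises. The proof of (ii) builds on the two-particle theory of \cite{FIKP,P}.
\end{rem}

\begin{rem}
We have not located the boundary between the two regimes of Proposition \ref{strong}, and that proposition does not treat drifts. Nor do we have a closed form for \eqref{delta} in codimension three or more.
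\end{rem}

\appendix
\section{Appendix}

\subsection{Tools}

An \emph{elliptic martingale} is a continuous martingale $Y$ in $\R^N$ with $d\langle Y\rangle=a(t)\,dt$, where the eigenvalues of $a(t)$ lie in a fixed interval $[1/\Lambda,\Lambda]$. It is an \emph{$\eta$-perturbation} of $A$ if $\|a(t)-A(Y(t))\|\le\eta$ for almost every $t$. Estimates for a deterministic starting point will also be applied conditionally after stopping times. We write $B(x,r)$ for a ball and $B_r$ for $B(0,r)$. Constants $c,C>0$ may change from line to line. We use the following standard facts; see \cite{K} and \cite[Chapters I and V]{B}.

\smallskip
(T1) Up to the exit time $\tau$ from a ball, $\E\int_0^\tau|f(Y)|\,dt\le C\|f\|_{L^N}$. With positive probability, $Y$ stays close to any given continuous path from $Y(0)$ on a bounded time interval. For every measurable $A$ with eigenvalues in $[1/\Lambda,\Lambda]$, a martingale with $a(t)=A(Y(t))$ exists.

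\smallskip
(T2) For piecewise constant $A$ this martingale is unique in law \cite{BP}, hence strong Markov. A locally bounded function $u$ is \emph{$A$-harmonic} in an open set if $u(Y)$ is a martingale up to the exit from each compact subset. Such functions satisfy the H\"older estimate and the Harnack inequality of Krylov and Safonov. If $O$ is bounded, open and connected and $K\subset O$ is compact, then $\E\int_0^{1\wedge\tau_O}1_B(Y)\,dt\ge c$ whenever $Y(0)\in K$, $B\subset K$ and $|B|\ge\eps$. The constants depend on $A$ only through $\Lambda$.

\smallskip
(T3) Let $A$ be piecewise constant. Suppose that the starting points of elliptic martingales $Y^k$ converge, and that $a^k(t)-A(Y^k(t))\to0$ uniformly outside each neighborhood of the hyperplanes. Then $Y^k$ converges in law to the diffusion with covariance $A$. Indeed, the laws are tight, and by (T1) each limit solves the martingale problem, which is well posed. Exit positions from balls and annuli converge as well. Thus locally uniform limits of $A_k$-harmonic functions are $A$-harmonic when $A_k\to A$.

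\smallskip
(T4) The mean exit time from $B(Y(0),r)$ lies between $cr^2$ and $Cr^2$. Suppose that a path confined to a ball of radius $R$ is cut at successive exits from balls centered at its current position, with radii in $[r,R]$. Then the mean number of pieces is at most $C(R/r)^2$.

\subsection{Proof of Lemma \ref{cone}}\label{pfcone}

In the new clock, $\rho:=\log|U|$ has the drift $b(\Theta)$, where $b(\theta):=\frac12\tr A^z(\theta)-\theta'A^z(\theta)\theta$, and a martingale part with variance rate in $[1/\Lambda,\Lambda]$. In particular $\rho$ cannot explode, and the new clock runs through $[0,\infty)$.

Let $Qf(\theta):=\E_\theta\int_0^\infty e^{-s}f(\Theta_s)\,ds$. If $0\le f\le1$, one of $f$ and $1-f$ is at least $1/2$ on half of the sphere. The occupation bound in (T2), applied in an annulus, gives $\osc Qf\le(1-c)\osc f$. Hence $Q$ has a unique invariant probability $\nu$. Since $Q$ commutes with the semigroup, $\nu$ is also the unique invariant probability of $\Theta$.

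The number $\lambda:=\int b\,d\nu$ has the sign of $\delta-2$. The series $\chi:=\sum_{k\ge1}Q^k(b-\lambda)$ converges uniformly, and $\chi=Q(\chi+b-\lambda)$. Therefore $\chi(\Theta_s)+\int_0^s(b(\Theta)-\lambda)$ is a martingale. It follows that $\rho_s-\rho_0-\lambda s$ stays within a constant of a martingale whose unit increments have bounded conditional variances. For stopping times $S$ this gives
\begin{equation}\label{doob}
\E\sup_{s\le S}|\rho_s-\rho_0-\lambda s|^2\le C(1+\E S).
\end{equation}
Let $p$ be the probability that $|U|$ reaches $R$ before $r$, where $r<|U(0)|<R$. Optional stopping yields
\begin{equation}\label{ruin}
p\ge\frac{\log(|U(0)|/r)-C}{\log(R/r)}\ \text{ if }\lambda\ge0,\qquad
1-p\ge\frac{\log(R/|U(0)|)-C}{\log(R/r)}\ \text{ if }\lambda\le0 .
\end{equation}
These constants depend only on $d$ and $\Lambda$. Letting $r\to0$ shows that the origin is not hit when $\lambda\ge0$. The case $\lambda<0$ is contained in the next lemma.

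\begin{lm}\label{soft}
If $\delta(z)\ne2$, there is $\eta>0$ such that the following holds for all $\eta$-perturbations $Y$ of $A^z$ with $Y(0)\ne0$. If $\delta(z)>2$, then $Y$ never hits the origin. If $\delta(z)<2$, its hitting time $T_0$ satisfies $\PP(T_0>t|Y(0)|^2)\to0$ as $t\to\infty$, uniformly in $Y$.
\end{lm}

\begin{proof}
Apply \eqref{doob} with $S=2L/|\lambda|$ and $L$ large. With probability at least $3/4$, the first change of $\log|U|$ by $\pm L$ has the sign of $\lambda$. By (T3), scaling and compactness of the sphere, the same holds for $Y$ with probability at least $2/3$ when $\eta$ is small.

Observe $\log|Y|$ each time it changes by $L$. If $\lambda>0$, the resulting walk cannot tend to $-\infty$. If $\lambda<0$, it rises $j$ levels above its start with probability at most $2^{-j}$, and it visits each level at most three times on average. A step from level $i$ has mean duration at most $Ce^{2L(i+1)}|Y(0)|^2$. Summing over $i<j$ and using Markov's inequality proves the claim.
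\end{proof}

\subsection{A quantitative stability estimate}

The critical case needs a rate in (T3). The idea is that harmonic functions become affine near a face faster than the number of returns to that face grows. The Harnack comparison below is modeled on \cite{BP}, and the blow-up argument on \cite{Si}. Put
\[
\omega_u(r):=\inf_{P\text{ affine}}\ \sup_{B_r}|u-P| .
\]

\begin{lm}\label{reg}
Let $A$ be piecewise constant for a finite family of hyperplanes through the origin of $\R^N$, whose intersection $F$ has codimension $d\ge1$. Write $x=(y,z)\in F^\perp\times F$. There are $\beta'<\beta$ and $\eta_0,C>0$ such that, for $0<r<1$:
\begin{enumerate}
\item[(a)] every $\eta_0$-perturbation of $A$ spends mean time at most $Cr^{2-\beta'}$ in $\{|y|\le r\}$ before $|y|$ reaches $2$;
\item[(b)] if $\widetilde A$ is piecewise constant and within $\eta_0$ of $A$, and $u$ is $\widetilde A$-harmonic in $B_1$ with $|u|\le1$, then $\omega_u(r)\le Cr^\beta$.
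\end{enumerate}
\end{lm}

\begin{proof}
\emph{Step 1: the exponents.} If $d=1$, take $\beta'=1$ and $\beta=3/2$. Then (a) follows from the occupation-time formula, and harmonic functions of $y$ alone are affine.

Let $d\ge2$, and consider the $y$-component, which is itself a diffusion. Let $h(y)$ be its probability of reaching radius $R$ before radius $1/2$, and let $p(R):=\min_{|y|=1}h(y)$. We claim that for some $\gamma>0$ and all large $R$, harmonic functions of $y$ satisfy
\begin{equation}\label{gap}
\osc_{B_1}u\le CR^{-\gamma}p(R)\osc_{B_R}u .
\end{equation}
Normalize so that $u(0)=0$ and $\osc_{B_R}u=1$. Let $v$ be harmonic in the annulus, with boundary values $u$ on the outer sphere and $0$ on the inner one. Then $|v|\le h$ and $|u-v|\le m:=\sup_{B_{1/2}}|u|$.

Let $I(s)$ be the range of $v/h$ on the sphere of radius $s$. By the strong Markov property, $v/h$ takes its values in $I(2s)$ on $\{1/2<|y|\le2s\}$. Apply Harnack's inequality to $h$, to $h\max I(2s)-v$ and to $v-h\min I(2s)$. This gives $|I(s)|\le(1-c)|I(2s)|$ for $1\le s\le R/2$, and hence $|I(s)|\le C(s/R)^\gamma$.

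Since $u(0)=0$, the function $u$ vanishes somewhere on the sphere of radius $s$, and at that point $|v|\le m$. Harnack's inequality for $h$ and the maximum principle now give
\[
\sup_{B_s}|u|\le Cm+C_sR^{-\gamma}p(R),
\]
with $C$ independent of $s$. By the H\"older estimate we can fix $s$ so large that $Cm\le\frac12\sup_{B_s}|u|$. This proves \eqref{gap}.

Fix $R$ so that $CR^{-\gamma}\le1/4$ in \eqref{gap}, and define $\beta'<\beta$ by $R^{-\beta'}=p(R)/2$ and $R^{-\beta}=p(R)/3$. Applying \eqref{gap} to a linear function shows that $\beta<1$. Iterating \eqref{gap} shows that entire harmonic functions of $y$ with growth $O(|y|^\beta)$ are constant.

By (T3), for small $\eta_0$ a perturbation started at $|y|=1$ reaches radius $R$ before radius $1/2$ with probability at least $R^{-\beta'}$. By scaling and iteration, from radius $2r$ it reaches $2$ before $r$ with probability at least $cr^{\beta'}$. Thus it makes on average at most $Cr^{-\beta'}$ passages from $\{|y|\le r\}$ to $\{|y|=2r\}$. Each has mean duration at most $Cr^2$, which proves (a).

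\emph{Step 2: an entire $A$-harmonic function $v$ with growth $O(|x|^\beta)$ is affine.} For $e\in F$ the difference $v(\cdot+e)-v$ is harmonic. By the H\"older estimate, taking this difference lowers the growth exponent by a fixed amount. Hence all differences of high enough order vanish, and $v$ is a polynomial in $z$ of degree at most $\beta$. If $d\ge2$, then $v$ depends only on $y$ and is constant by Step 1. If $d=1$, then $v=v_0(y)+z'v_1(y)$. The components of $v_1$ are harmonic, hence affine, and the growth bound makes them constant. Then $v_0$ is harmonic, hence affine.

\emph{Step 3: proof of (b).} If (b) fails for all $\eta_0$ and $C$, there are $A_k\to A$, corresponding harmonic functions $u_k$, and $r_k\to0$ such that
\[
r_k^{-\beta}\omega_{u_k}(r_k)\ge\tfrac12\sup_{r_k\le r\le1}r^{-\beta}\omega_{u_k}(r)\longrightarrow\infty .
\]
Let $P_k$ be a best affine approximation to $u_k$ on $B_{r_k}$, and put $v_k(x):=(u_k-P_k)(r_kx)/\omega_{u_k}(r_k)$. Then $|v_k|\le1$ on $B_1$, $\omega_{v_k}(1)=1$, and $\omega_{v_k}(s)\le2s^\beta$ for $1\le s\le1/r_k$. So the $v_k$ are locally bounded, and by (T2) and (T3) a subsequence converges locally uniformly to an entire $A$-harmonic function $v$. It satisfies $\omega_v(1)=1$ and $\omega_v(s)\le2s^\beta$ for $s\ge1$.

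The gradients of the best affine approximations to $v$ on $B_{2^j}$ and $B_{2^{j+1}}$ differ by $O(2^{j(\beta-1)})$. As $\beta\ne1$, summation shows that $v$ differs from an affine function by $O(1+|x|^\beta)$. By Step 2, $v$ is affine, which contradicts $\omega_v(1)=1$.
\end{proof}

\begin{lm}\label{stab}
Fix a finite family of hyperplanes in $\R^N$ and the bound $\Lambda$. There is $\gamma>0$ such that, for each open $O$ and compact $K\subset O$,
\[
|\E u(Y(\tau))-u(Y(0))|\le C_{K,O}\,\eta^\gamma .
\]
This holds for every piecewise constant $A$, every $A$-harmonic $u$ on $O$ with $|u|\le1$, every $\eta$-perturbation $Y$ of $A$, and every stopping time $\tau$ up to which $Y$ stays in $K$.
\end{lm}

\begin{proof}
Cover $K$ by small balls and cut the path as in (T4). After translation and scaling, this reduces the claim to finitely many model cases, one for each face, without changing $\gamma$. In a model case $K=\overline B_1$, $O=B_3$, and all the hyperplanes pass through the origin. We use induction on the codimension $d$ of their intersection $F$. If there are no hyperplanes, $A$ is constant and It\^o's formula gives the claim.

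Let $d\ge1$. The possible coefficients $A$ form a compact set, so it is enough to treat those near a given one, and small $\eta$. The constants of Lemma \ref{reg} are then uniform. Fix a small $r$, and cut the path into pieces of two kinds.

From a point $x=(y,z)$ with $|y|\ge r$, run until the exit from $B(x,|y|/4)$. The ball $B(x,|y|/2)$ meets only faces of codimension less than $d$. By the induction hypothesis, scaling, translation along $F$ and compactness of the unit sphere of $F^\perp$, such a piece changes the mean of $u$ by at most $C\eta^\gamma$. By (T4), the mean number of these pieces is at most $Cr^{-2}$.

From a point with $|y|<r$, run until the exit from $B(x,r)$. Affine functions of $Y$ are martingales, so by Lemma \ref{reg}(b), centered at $(0,z)$, such a piece changes the mean of $u$ by at most $Cr^\beta$. By Lemma \ref{reg}(a) and (T4), the mean number of these pieces is at most $Cr^{-\beta'}$.

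The total error is at most $C(\eta^\gamma r^{-2}+r^{\beta-\beta'})$. Taking $r=\eta^{\gamma/3}$ gives a positive power of $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

Let $z\in F$ and $\eta>0$. While $X$ stays in a small ball $O$ about $z$, the process $Y:=\Pi(X-z)$ is an $\eta$-perturbation of $A^z$, and $Y=0$ means that $X\in F$. After $X$ leaves $O$, we continue $Y$ with covariance $A^z$ on an extension of the probability space.

For (i), choose $\eta$ as in Lemma \ref{soft}. With positive probability, $X(T/2)$ is within $\eps$ of $z$. For a suitable $t$ independent of $\eps$, the process $Y$ then hits zero within time $t\eps^2$ with conditional probability at least $3/4$. If $\eps$ is small, then $t\eps^2<T/2$, and $X$ leaves $O$ within that time with probability at most $1/4$. This proves (i).

For (ii) and (iii), it suffices to find about each point of $F$ a ball $O$ such that $X$, started in $O\setminus F$, does not hit $F$ before leaving $O$. Indeed, countably many such balls cover $F$. By (T1) there is also a countable dense set of times at which $X$ is almost surely outside $F$, and we can restart $X$ at these times. Part (ii) now follows from Lemma \ref{soft}.

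For (iii), choose $O$ so that the concentric ball of twice the radius meets only hyperplanes containing $F$. Let $\gamma_0$ be a H\"older exponent there. Start $X$ in $O$ at a small distance $r$ from $F$, and let $z$ now be the nearest point of $F$. Define $Y$ as above, but with the ball $B(z,\sqrt r)$, so that $\eta=Cr^{\gamma_0/2}$. With $\gamma$ from Lemma \ref{stab}, fix $\kappa\in(1,2)$ such that
\[
2(\kappa-1/\kappa)<\gamma\gamma_0/2 .
\]
Let $\tau$ be the exit time of $Y$ from $\{r^\kappa<|y|<r^{1/\kappa}\}$. Since $\E\tau\le Cr^{2/\kappa}$, the probability that $X$ leaves $B(z,\sqrt r)$ before $\tau$ is at most $Cr^{2/\kappa-1}$, which tends to zero.

Fix a small $\eps>0$. Let $u(y)$ be the probability that the diffusion with covariance $A^z$ reaches radius $(1+\eps)r^{1/\kappa}$ before radius $(1-\eps)r^\kappa$. Because $\delta(z)\ge2$, \eqref{ruin} gives $u(Y(0))\ge\kappa/(\kappa+1)-o(1)$ as $r\to0$. The function $|y|^{-p}$ is subharmonic for large $p$, and using it as a barrier gives $u\le C\eps$ on $\{|y|=r^\kappa\}$. Cut the path of $Y$ at exits from the balls $B(y,\eps|y|/4)$. Lemma \ref{stab}, scaling and (T4) yield
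\[
|\E u(Y(\tau))-u(Y(0))|\le C_\eps\,r^{\gamma\gamma_0/2}\,r^{-2(\kappa-1/\kappa)}=o(1).
\]
Hence the distance from $X$ to $F$ reaches $r^{1/\kappa}$ before $r^\kappa$ with probability at least $\kappa/(\kappa+1)-C\eps-o(1)$. All the estimates are uniform in $z$. For a suitable $\eps$, this probability is at least $1/2$ for all $r\le r_0$.

Observe the distance at the levels $r_0^{\kappa^j}$, $j\ge0$. The index $j$, stopped when it reaches $0$ or when $X$ is observed outside $O$, is a nonnegative supermartingale. So it cannot tend to infinity. We may take $r_0$ below the initial distance, and by continuity only finitely many passages from level $0$ to level $1$ occur in finite time. Thus $F$ is not hit before $X$ leaves $O$. \qed

\subsection{Proof of Proposition \ref{ridge}}

In the angular coordinate, the generator of $\Theta$ is $\frac12wf''-qf'$. Its invariant density is therefore a periodic solution of $(w\nu)'+2q\nu=\text{constant}$, and these solutions form a one-dimensional space. Inside each sector, $w'=-2q$ and $q'=2b$, where $b$ is the drift from Section \ref{pfcone}. Consequently
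\[
(mw)'=-2mq,\qquad K'=\frac{H-1}{mw},\qquad \int_0^{2\pi}\frac qw\,d\theta=\frac12\log H .
\]
The function $mK$ is periodic and positive, and it solves the stationary equation. So $\nu$ is proportional to $mK\,d\theta$. The periodic function $mqK$ has total increment zero over a period, that is,
\[
0=2\int_0^{2\pi}b\,mK\,d\theta+\frac12(H-1)\log H+\sum_jc_jK(\theta_j).
\]
Hence $\lambda=-J\big/\bigl(2\int_0^{2\pi}mK\,d\theta\bigr)$. \qed

\subsection{Proof of Proposition \ref{bal}}

By Propositions \ref{main} and \ref{ridge}, it remains to assume $c\le0$ and to prove $\delta(z)>2$ for $z$ in a face of codimension $d\ge3$. As in Williams's treatment of the skew-symmetric case \cite{W}, we exploit Lebesgue measure.

Let $M:=mA^z$ on $\R^d$, with the weights belonging to $z$. The jump of $M\mathbf n$ across each wall is a constant vector tangent to that wall. Integrating by parts in each chamber, and then in each wall, gives
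\[
\int\tr(M\nabla^2\varphi)\,du=\sum_{\text{ridges }E}c_E\int_E\varphi\qquad\text{for }\varphi\in C_c^\infty(\R^d).
\]
Here $c_E$ is the sum \eqref{c} computed from $M$. It is nonpositive, as one sees by letting a point of the corresponding ridge tend to $z$. Thus the mollifications $M^\eps$ of $M$ satisfy $\sum_{i,j}\partial_i\partial_jM^\eps_{ij}\le0$. For their semigroups and $0\le f\in C_c^\infty$,
\[
\frac d{dt}\int P_t^\eps f\,du=\frac12\int\Bigl(\sum_{i,j}\partial_i\partial_jM^\eps_{ij}\Bigr)P_t^\eps f\,du\le0 .
\]
By (T3) and Fatou's lemma, $\int P_tf\le\int f$ for the diffusion with covariance $M$. This diffusion is a time change of $U$.

Let $r<1$. If the diffusion enters $B_r$ before time $t$, it then spends mean time at least $cr^2$ in $B_{2r}$ before time $t+1$. The probability that it stays in $B_R$ until time $t$ is at most $C_R/t$. Therefore
\[
\int_{1<|u|<2}\PP_u(|U|\text{ reaches }r\text{ before }R)\,du\le C(t+1)r^{d-2}+C_R/t .
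\]
With $t=r^{-1/2}$ the right side is $O(r^{1/2})$. If $\delta(z)\le2$ and $R$ is large, \eqref{ruin} bounds the left side below by $c/\log(R/r)$. This is a contradiction as $r\to0$. \qed

\subsection{Proof of Proposition \ref{local}}

The ranked particles satisfy
\begin{equation}\label{ranked}
dX_{(k)}=\sigma_k\,dB_k+d\ell_k-d\ell_{k-1},
\end{equation}
where the $B_k$ are independent Brownian motions, $\ell_0=\ell_n=0$, and $\ell_k$ is continuous and nondecreasing and grows only when $X_{(k)}=X_{(k+1)}$; see \cite[Section 2]{IKS}. The gaps solve a Skorokhod problem of Harrison--Reiman type, whose solution is unique and is a Lipschitz function of the driving path in the supremum norm \cite{DI}. Let $U$ be the projection of $X$ onto $\{\sum x_i=0\}$, and suppose $|U(0)|=1$. By scaling, we may take $\sigma_1=1$ and the other $\sigma_k$ small.

First solve \eqref{ranked} with $\sigma_2=\dots=\sigma_n=0$, starting from $y_1\ge\dots\ge y_n$. Define $\zeta(t)\le y_1$ by $\sum_k(y_k-\zeta(t))^+=-\min_{s\le t}B_1(s)$. Direct substitution shows that the solution is
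\[
X_{(1)}=\zeta+B_1-\min B_1,\qquad X_{(k)}=y_k\wedge\zeta\quad(k\ge2),\qquad \ell_k=\sum_{j>k}(y_j-\zeta)^+\quad(k\ge1).
\]
All the particles coincide when $B_1$ first reaches $-\sum_k(y_k-y_n)$, a level that is at least $-2n$.

Choose $t$ and $C$ so that, with probability at least $2/3$, $B_1$ reaches $-2n$ before time $t$ and all the $|B_k|$ are at most $C$ on $[0,t]$. Choose $L$ so that on this event the degenerate solution has $|U|\le e^L/2$ on $[0,t]$. By the Lipschitz property, when $\sigma_2,\dots,\sigma_n$ are small, the true $|U|$ reaches $e^{-L}$ before $e^L$ on this event, whatever the initial direction. The random walk argument of Lemma \ref{soft} shows that $U$ hits the origin. Hence $\delta<2$ on the line, and Proposition \ref{main}(i) applies. \qed

\subsection{Preliminaries on strong solutions}\label{prel}

In \eqref{rank} the process $W$ is a functional of $X$, so the law of $(X,W)$ is unique. If a strong solution exists, every weak solution is therefore the same nonanticipating functional of its Brownian motion. This gives pathwise uniqueness, also for solutions defined only up to a stopping time, since these can be extended. The converse is the Yamada--Watanabe theorem.

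Pathwise uniqueness holds for two particles from every starting point \cite{FIKP,P}. For a short time after any stopping time, each group of tied particles evolves autonomously. Consequently, \emph{two solutions with the same Brownian motion can first separate only at a time when some tied group lacks pathwise uniqueness.}

For $n=3$, let $\Pi$ be the projection onto $\{\sum x_i=0\}$, and put $U:=\Pi X$ and $\alpha:=\alpha_2$. By \eqref{ranked}, the gaps have covariance $\left(\begin{smallmatrix}a_1+a_2&-a_2\\-a_2&a_2+a_3\end{smallmatrix}\right)$ and reflection vectors $(2,-1)'$ and $(-1,2)'$. After the covariance is normalized, they form a reflected Brownian motion in a wedge of angle $\arctan(\Delta_2/a_2)$. Its angles of reflection, measured toward the vertex, satisfy $\tan\theta_1=(a_1-a_2)/(2\Delta_2)$ and $\tan\theta_2=(a_3-a_2)/(2\Delta_2)$. Suppose $\alpha>0$. The function $\Phi=r^\alpha\cos(\alpha\theta-\theta_1)$ of \cite{VW} is harmonic and has zero derivative along the reflection vectors. Regarded as a function of $U$, it satisfies
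\begin{equation}\label{Phi}
c|U|^\alpha\le\Phi(U)\le C|U|^\alpha,
\end{equation}
and $\Phi(U)$ is a local martingale from any stopping time to the next zero of $U$. Given a second solution $\widetilde X$, we write $D:=\Pi(X-\widetilde X)$.

\subsection{Proof of Proposition \ref{strong}(i)}

First let $n=3$, $x_0=0$ and $\alpha>2/3$, and suppose that a strong solution exists.

\emph{Step 1: a coupling.} Write $s_i:=\sigma_{r_i(X)}$ and $\tilde s_i:=\sigma_{r_i(\widetilde X)}$. For small $\eta>0$, (T1) provides two solutions from the origin, in a common filtration, with
\[
d\langle X_i,\widetilde X_j\rangle=1_{\{i=j\}}\,(s_i\tilde s_i-\eta^2/2)\,dt .
\]
Their driving Brownian motions satisfy $\E|W(t)-\widetilde W(t)|^2\le C\eta^2t$. Both solutions are the same measurable functional of their Brownian motions. By Lusin's theorem, $D\to0$ in probability as $\eta\to0$, locally uniformly in time.

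\emph{Step 2: a submartingale.} Put $v:=s-\tilde s$. The covariance rate of $D$ is $\Pi\diag(v_i^2)\Pi+\eta^2\Pi$. On the plane $\{\sum x_i=0\}$ the first matrix has trace $\frac23|v|^2$ and determinant $\frac13\sum_{i<j}v_i^2v_j^2$. Since $v_1+v_2+v_3=0$, this determinant equals $|v|^4/12$. The eigenvalues are therefore $|v|^2/2$ and $|v|^2/6$.

For $2/3<\kappa<1$, apply It\^o's formula to $(|D|^2+\eps)^{\kappa/2}$. Its drift is at least
\[
\frac\kappa2(|D|^2+\eps)^{\kappa/2-1}\Bigl[\frac12\Bigl(\kappa-\frac23\Bigr)|v|^2+\kappa\eta^2\Bigr].
\]
Letting $\eps\to0$, we obtain for integrable stopping times $S\le T$
\begin{equation}\label{sub}
\E\bigl[|D(T)|^\kappa-|D(S)|^\kappa\bigm|\mathcal F_S\bigr]\ge c_\kappa\,\E\Bigl[\int_S^T|D|^{\kappa-2}(|v|^2+\eta^2)\,dt\Bigm|\mathcal F_S\Bigr].
\end{equation}

\emph{Step 3: the gain after a triple collision.} Fix $\kappa\in(2/3,\alpha)$, put $f(D):=|D|^\kappa+|D|^\alpha$, and define $\eps$ by $\eps^{\alpha-\kappa}=\eta^2$. Let $\tau\le1$ be a stopping time, and put $r:=|D(\tau)|$ and $h:=(r\vee\eps)^2$. We claim that on $\{U(\tau)=0\}$,
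\begin{equation}\label{gain}
\E\bigl[f(D(\tau+h))-f(D(\tau))\bigm|\mathcal F_\tau\bigr]\ge c\,h^{\alpha/2},
\end{equation}
with $c$ independent of $\eta$.

If $r<\eps$, then at each time in $[\tau,\tau+h]$ we have $|D|\le C\eps$ with conditional probability at least $1/2$. So \eqref{sub} gives a gain of at least $c\eta^2\eps^\kappa=c\eps^\alpha$.

If $r\ge\eps$, then $|\Pi\widetilde X(\tau)|=r$, so some particle $i$ of $\widetilde X(\tau)$ is at distance at least $r/2$ from the other two. For a small constant $t_0$, with probability at least $5/6$ no coordinate of either solution moves by $r/5$ during time $t_0r^2$. On this event $\tilde s_i$ is constant and $|D|\le2r$. On the other hand, $X$ restarts from a triple point, so its conditional law is invariant under permutations. At almost every later time the rank of $X_i$ is thus uniformly distributed. As the $\sigma_k$ are not all equal, $s_i$ differs from $\tilde s_i(\tau)$ with probability at least $1/3$. Hence, at almost every time in $[\tau,\tau+t_0r^2]$, we have $|v|\ge c$ and $|D|\le2r$ with probability at least $1/6$. Now \eqref{sub}, with exponent $\alpha$, gives a gain of at least $cr^\alpha$. This proves \eqref{gain}.

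\emph{Step 4: the contradiction.} Let $\tau_0=0$, define $h_j$ from $\tau_j$ as above, and let $\tau_{j+1}$ be the first zero of $U$ after $\tau_j+h_j$. Let $T$ be the maximum of $1$ and the times $\tau_j+h_j$ with $\tau_j<1$. This is a stopping time, and $T\le1+\eps^2+\sup_{t\le1}|D(t)|^2$. By \eqref{sub}, \eqref{gain} and the properties of $\Phi$,
\[
\E f(D(T))\ \ge\ c\,\E\sum_{\tau_j<1}h_j^{\alpha/2}\ \ge\ c\,\E\sum_{\tau_j<1}\Phi(U(\tau_j+h_j))\ \ge\ c\,\E\,\Phi(U(T)).
\]
The last step uses $\Phi(U(T))=\sum_{\tau_j<1}\Phi(U(\tau_{j+1}\wedge T))$. As $\eta\to0$, we have $T\to1$ and $D(T)\to0$ in probability, while $\E|D(T)|^2$ stays bounded. So the left side tends to zero. The right side has lower limit at least $c\,\E\,\Phi(U(1))>0$, a contradiction.

\emph{Step 5: general $n$ and $x_0$.} We have shown that the three-particle system with variances $a_{k-1},a_k,a_{k+1}$ has two different solutions from the origin with the same Brownian motion. By scaling, they can be chosen to differ, with positive probability, before either leaves a prescribed small ball. By Propositions \ref{main} and \ref{ridge}, the $n$-particle system hits with positive probability a compact part of a ridge on which the ranks $k-1,k,k+1$ are tied. At the hitting time, attach these two solutions to the tied particles. Drive the other particles by common independent Brownian motions, and stop before different groups can meet. This violates pathwise uniqueness up to a stopping time, so no strong solution exists. \qed

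\subsection{Proof of Proposition \ref{strong}(ii)}

The mechanism is that ordinary double collisions contract the difference between two solutions.

\begin{lm}\label{contr}
Let $n=3$, and let $a^0$ be a nonconstant arithmetic progression. There are $K,c>0$ such that the following holds for all $a$ near $a^0$. For any two solutions with the same Brownian motion and $D(0)\ne0$, with probability at least $c$ we have $|D|<K|D(0)|$ for as long as $D$ has not vanished.
\end{lm}

\begin{proof}
All estimates below are uniform for $a$ near $a^0$.

\emph{Step 1: one trial.} Suppose that $q:=|D(0)|/|U(0)|$ is small, and scale so that $|U(0)|=1$. For a large integer $L$, let $T$ be the first time at which $\log(|D|/q)$ leaves $(-3L,L)$ or $\log|U|$ leaves $(-L,L)$. Call the trial a success if $|D(T)|=e^{-3L}q$. We show that $L$, the neighborhood of $a^0$, and $q_0>0$ can be chosen so that success has probability at least $3/4$ whenever $q\le q_0$.

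Put $\eps:=2e^Lq$, and call a pair $\{i,j\}$ \emph{close} when $|X_i-X_j|\le\eps$. Up to time $T$, only a close pair can be ordered differently by the two solutions, and for small $q$ at most one pair is close at a time. Let $\varrho_1$ be the first time a pair is close, and let $\varrho_{m+1}$ be the first time after $\varrho_m$ that a different pair is close. The process $D$ is constant before $\varrho_1$. Put $N:=12L$. We need three estimates.

(a) Consider the interval $[\varrho_m,\varrho_{m+1}]\cap[0,T]$. Let $\{i,j\}$ be the pair that is close at $\varrho_m$, and let $l$ be the third particle. On this interval $X_l-\widetilde X_l$ is constant, and $(X_i,X_j)$ and $(\widetilde X_i,\widetilde X_j)$ solve the same two-particle equation, whose two volatilities are distinct. We have $d(X_i-\widetilde X_i)=v\,dW_i$ and $d(X_j-\widetilde X_j)=-v\,dW_j$, where $v=0$ when the two orders agree and $|v|\ge c$ otherwise. Hence
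\[
\zeta_m:=\tfrac12(D_i+D_j)-D_l+\tfrac12\sqrt{-1}\,(D_i-D_j)
\]
is a conformal martingale. It satisfies $\frac12|D|^2\le|\zeta_m|^2\le\frac32|D|^2$.

By two-particle uniqueness and translation invariance, $D_i-D_j$ is absorbed at zero. So $\arg\zeta_m$ is a martingale confined to an interval of length $\pi$. The martingale $\log|\zeta_m|$ has the same quadratic variation, whose mean is therefore at most $\pi^2$. Let $M$ be the martingale formed by adding the increments of $\log|\zeta_m|$ over these intervals for $m\le N$. Then
\[
\PP(\sup|M|\ge L/2)\le4\pi^2N/L^2,
\]
which is small for large $L$.

(b) We claim that $|D_i-D_j|(\varrho_{m+1})/q\to0$ in probability on $\{\varrho_{m+1}<T\}$, as $q\to0$ with $L$ fixed. On the interval in (a), $G:=|D_i-D_j|$ is a nonnegative martingale bounded by $\eps$, so $\E\langle G\rangle\le\eps^2$. Fix $\vartheta\in(0,1)$. As long as $G>\vartheta q$, the two orders differ whenever $X_i-X_j$ lies in a certain one of the intervals $(0,\vartheta q)$ and $(-\vartheta q,0)$. At those times $\langle G\rangle$ grows at a rate of at least $c$.

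Now $X_i-X_j$ is a Brownian motion started within $\eps$ of zero. On $\{\varrho_{m+1}<T\}$ the length of the interval is bounded below in probability, because $U$ must travel a distance of at least $ce^{-L}$. By scaling and recurrence, the time that this Brownian motion spends in either small interval, divided by $q^2$, tends to infinity in probability. So, outside an event of vanishing probability, $G$ is at most $\vartheta q$ at some time of the interval. After that it exceeds $\sqrt\vartheta\,q$ with probability at most $\sqrt\vartheta$. This proves the claim.

When $D_i=D_j$ we have exactly $|\zeta_{m+1}|=|\zeta_m|/\sqrt2$. Also $|D|\ge e^{-3L}q$ before $T$, and $\frac12\log2>\frac13$. Therefore, with probability tending to one as $q\to0$,
\[
\log|\zeta_{m+1}(\varrho_{m+1})|-\log|\zeta_m(\varrho_{m+1})|\le-\tfrac13\qquad\text{for all }m\le N\text{ with }\varrho_{m+1}<T .
\]

(c) Let $S$ be the time, in the clock of $\Theta$, needed to see $N+1$ ties, each involving a different pair from the one before. Adjacent rays in the plane of $U$ correspond to different pairs, and $\Theta$ is a nondegenerate diffusion on the circle with bounded coefficients. So $\E S\le CN$. By \eqref{doob}, $\log|U|$ leaves $(-L,L)$ by that time with probability at most $C(\sqrt N+|\lambda|N)/L$. This is small when $L$ is large and $a$ is near $a^0$, since $\lambda\to0$ as $a\to a^0$ by the proof of Proposition \ref{ridge}. Tied pairs are close, so $\varrho_{N+1}\wedge T$ occurs no later than the last of these ties.

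Outside the exceptional events in (a), (b) and (c), $\log|U|$ stays in $(-L,L)$ up to $\varrho_{N+1}\wedge T$, and $\log(|D|/q)$ stays below $L/2+1$. If $\varrho_{N+1}<T$, then at $\varrho_{N+1}$ we would have
\[
\log(|D|/q)\le L/2+1-N/3<-3L,
\]
which is impossible. So the trial is a success, as required.

\emph{Step 2: repeated trials.} A success lowers $\log|D|$ by $3L$ and lowers $\log(|D|/|U|)$ by at least $2L$. A failure raises them by at most $L$ and $2L$, respectively. Start with $q\le q_0$. By comparison with a biased random walk, with probability at least $2/3$ the failures never outnumber the successes. On this event every trial starts with $|D|/|U|\le q_0$. Moreover $|D|\le e^L|D(0)|$ throughout, and $D\to0$ along the trials. If the trials accumulate at a finite time, then $D$ vanishes there. This proves the lemma when $q\le q_0$.

\emph{Step 3: reaching $q\le q_0$.} Otherwise, scale so that $|D(0)|=1$, and translate each solution so that all six initial coordinates are bounded by $1+1/q_0$. Change the measure so that $W(t)-(b,0,-b)'t$ is a Brownian motion on $[0,1]$. With new probability at least $1/2$, the martingale parts of all six coordinates are bounded by a constant independent of $b$. On this event both solutions keep the order $1,2,3$ on $[C/b,1]$, so $D$ is constant there. Thus $|D|\le C$ on $[0,1]$, while $|U(1)|\ge cb-C$. For a fixed large $b$ we get $|D(1)|\le q_0|U(1)|$. By the Cauchy--Schwarz inequality, the event has original probability at least $e^{-2b^2}/4$. Step 2 completes the proof.
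\end{proof}

Iterating Lemma \ref{contr} gives $s\in(0,1]$, the same for all $a$ near $a^0$, such that
\begin{equation}\label{tail}
\PP(|D|\text{ reaches }\eps\text{ before it vanishes})\le C(|D(0)|/\eps)^s .
\end{equation}
Since $\alpha=0$ at $a^0$, we can shrink the neighborhood so that $\alpha<s$ on it. We show that when $0<\alpha<s$, three particles have pathwise uniqueness from every starting point.

Take two solutions with the same starting point and Brownian motion. By Section \ref{prel}, once $D$ vanishes it stays zero until the next zero of $U$. Fix a small $r>0$ and divide time into cycles, the first of which begins at the first zero of $U$. A cycle begins with $U=D=0$. It runs until $|U|=r$, then until $D=0$, and then until $U=0$. By continuity of $U$, the cycles cannot accumulate.

The first part of a cycle has mean duration at most $Cr^2$, so $\E\sup|D|^2\le Cr^2$ over that part. By \eqref{tail}, $|D|$ reaches $\eps$ during a given cycle with conditional probability at most $C(r/\eps)^s$. By \eqref{Phi} and optional stopping, $|U|$ reaches a level $R>r$ during a given cycle with conditional probability at least $c(r/R)^\alpha$. So the mean number of cycles begun before $|U|$ reaches $R$ is at most $C(R/r)^\alpha$, and
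\[
\PP(|D|\text{ reaches }\eps\text{ before }|U|\text{ reaches }R)\le CR^\alpha\eps^{-s}r^{s-\alpha}.
\]
Letting $r\to0$ gives $D\equiv0$. The two solutions then have the same ranks at all times, so they coincide.

Finally, let $n$ be arbitrary and let $a^0$ be as in the proposition. At $a^0$ we have $\delta>2$ on all faces of codimension at least three, by Proposition \ref{bal}. By Lemma \ref{soft}, these faces remain polar for $a$ near $a^0$. The triple ridges with $\alpha_k\le0$ are polar too. So every tied group that ever occurs has at most two particles, or consists of the ranks $k-1,k,k+1$ with $\alpha_k>0$. In the latter case, if the neighborhood is small, $(a^0_{k-1},a^0_k,a^0_{k+1})$ is an arithmetic progression, and it is nonconstant by hypothesis. Every such group therefore has pathwise uniqueness. By Section \ref{prel}, two solutions never separate, and the solution is strong. \qed

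\end{document}
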